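\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\theoremstyle{remark}
\newtheorem*{claim}{Claim}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\dv}{div}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\step}[1]{\medskip\noindent\textsc{#1.}\ }

\title[The classification of rigid quartics]{Birational geometry of quartic 3-folds:\\ the classification of rigid quartics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 14E07; Secondary 14J30, 14E30}
\keywords{Quartic 3-folds, Sarkisov program, birational rigidity}

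\begin{document}
\begin{abstract}
This paper determines which $\Q$-factorial terminal quartic 3-folds are birationally rigid. They are the ones with only $cA_1$ points, with the exception of one explicit family. In particular any number of $A_n$ points with $n\le 8$ is allowed, and this bound is sharp.
\end{abstract}
\maketitle

\section*{Introduction}
The Minimal Model Program turns a uniruled 3-fold into a Mori fibre space, but the outcome is seldom unique. The set of all outcomes, up to square equivalence, is the \emph{pliability} of \cite{CM}. A Mori fibre space is \emph{birationally rigid} if it is alone in its pliability. Here I decide when this happens for a complex quartic $X\subset\P^4$.

Iskovskikh and Manin \cite{IM} proved rigidity for smooth quartics, Pukhlikov \cite{Pu1} for general quartics with one node, and Mella \cite{Me} for all $\Q$-factorial nodal quartics. The next singularities are the $cA_1$ points $xy+z^2+t^{n+1}=0$, also called $A_n$ points. Corti and Mella \cite{CM} conjectured that they preserve rigidity, and showed that a general $cA_2$ point destroys it. Ahmadinezhad and Kaloghiros \cite{AK} found many more non-rigid examples, and conjectured that a $\Q$-factorial terminal quartic is rigid exactly when it has only $cA_1$ points. Pukhlikov \cite{Pu2,Pu3} proved rigidity for general quartics with singularities $A_2$, $A_3$ or $A_2+A_1$. Sextic double solids with $cA_1$ points are treated in \cite{KOPP}.

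The answer for quartics differs from the conjectured one by a single family.

\begin{dfn}
Give the coordinates $x,y,z,t,u$ the weights $2,4,3,1,0$. A quartic is \emph{special} if, in suitable coordinates, its equation is
\[
u^2(xy+z^2)+(\text{monomials of weight at least }7)=0.
\]
\end{dfn}

\begin{thm}\label{th:A}
A $\Q$-factorial terminal quartic $X\subset\P^4_{\mathbb C}$ is birationally rigid if and only if all its singular points are of type $cA_1$ and $X$ is not special.
\end{thm}

A special quartic has an $A_n$ point with $n\ge9$, see Proposition \ref{pr:special}. This gives the optimal extension of Mella's theorem.

\begin{cor}
A $\Q$-factorial quartic 3-fold whose singular points are all of type $A_n$ with $n\le8$ is birationally rigid. In particular it is not rational. The bound $8$ cannot be improved.
\end{cor}

The last assertion is shown by an example.

\begin{exa}
Let $X$ be $u^2q_2+q_4=0$, where
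\[
q_2=xy+z^2,\qquad q_4=t^3y+tx^3+y^4+z^4.
\]
The surface $u=0$ is smooth, so the singular points of $X$ are singular on the cone $q_2=q_4=0$. For $y=1$ this cone lies over the smooth irreducible curve $t^3-tz^6+z^4+1=0$. For $y=z=0$ the derivatives in $t$ and $y$ give $x=t=0$. So $X$ has one singular point, of type $A_9$.

Let $\sigma$ change the sign of $u$. Removing the irreducible divisor $q_2=q_4=0$ from $X/\sigma$ leaves the complement of a quadric in $\P^3$. Hence $D+\sigma D$ is $\Q$-Cartier for every divisor $D$. Locally $X$ is $\xi\eta+\zeta^2=\theta^{10}$, and $\sigma$ changes the sign of all four coordinates. It fixes the generator $\xi=\zeta-\theta^5=0$ of the local class group, so $D$ is $\Q$-Cartier. Thus $X$ is $\Q$-factorial and special.
\end{exa}

The proof follows the scheme of \cite{Co2,CPR} and rests on Kawakita's list of extractions from a $cA_1$ point \cite{Ka}. The use of $E^3$ and of hyperplanes through a plane comes from \cite{Me}. The links in Proposition \ref{pr:rank} are those of \cite{CM}. The main new task is to deal with all extractions of discrepancy greater than one, with no assumption on the lines through the point. In discrepancy two the links are involutions, which I find from elliptic fibrations on a K3 surface. In higher discrepancy only special quartics have links.

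\section{Maximal singularities and the main theorem}

Throughout, $X=(F=0)$ is a $\Q$-factorial terminal quartic and $H$ is the hyperplane class. Then $\Cl X=\Z H$. So $X$ contains no plane, and its sections by hyperplanes and by irreducible quadrics are integral. Weights are listed in the order $x,y,z,t$, with $u$ of weight $0$, and $q_2=xy+z^2$. I begin with the non-rigid quartics.

\begin{pro}\label{pr:special}
If $X$ is special, it has an $A_n$ point with $n\ge9$, and it is birational to a $\Q$-factorial terminal hypersurface $X'_9\subset\P(1,1,1,3,4)$.
\end{pro}

\begin{proof}
The monomial $t^3y$ occurs in $F$, since $X$ has no double line. One of $x^3t$, $x^4$ occurs, since $X$ contains no plane. Absorb $u^2yz$ and $u^2y^2$ in $u^2xy$, and write $F=u^2q_2+\sum_{i\ge7}F_i$ by weight, with
\[
F_7=t^3y+c_1x^3t+c_2xzt^2+u(c_3txy+c_4tz^2+c_5x^2z).
\]
For the weights $(3,7,5,1)$ the initial form at $u=1$ is $y(x+t^3)+z^2+c_1x^3t+c_2xzt^2$. So this point is $A_n$ with $n\ge9$, and $n=9$ when $c_2^2+4c_1\neq0$.

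Let $e,z,q,t,u$ have degrees $1,1,1,3,4$, and define $X'$ by
\[
u^2q+\sum e^{i-7}F_i\big|_{y=1,\ x=eq-z^2}=0 .
\]
Then $X'\setminus(e=0)\cong X\setminus(y=0)$, and the divisor $e=0$ is integral. So $\Cl X'=\Z$, and only the points with $e=0$ need attention. The $u$-point is $\frac14(1,1,3)$. Any other singular point has $u=0$.

If $z=1$, then $t$ is a multiple root of $t^3-c_2t^2-c_1t$, and the derivative in $e$, namely $q(3c_1t+c_2t^2)+F_8$, vanishes. For $t=0$ this is impossible, because then $c_1=0$ and $F_8$ is the coefficient of $x^4$. For $t\ne0$ we have $3c_1t+c_2t^2=-t^3$. So there is at most one such point, and its quadratic part has rank at least $2$.

If $z=0$, then $t=0$ and $q=1$. The section $z=0$ is $u^2+t^3+c_1te^3+ce^5+\cdots=0$, where $c$ is the coefficient of $x^4$. This is $E_7$ or $E_8$. Hence $X'$ is terminal.
\end{proof}

\begin{pro}\label{pr:rank}
If $X$ has a singular point that is not $cA_1$, then $X$ is not rigid.
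\end{pro}

\begin{proof}
Write $F=u^2l_1l_2+ua_3+b_4$, where $l_1,l_2,a_3,b_4$ do not involve $u$. Suppose that $l_2$ and $a_3$ lie in an ideal $(l_1,l)$ with $l$ linear. Put $w=ul_1$. The section $l=\lambda l_1$ is then birational to a quartic in $\P(1,1,1,2)$, which is uniruled. So $X$ is birational to a Mori fibre space over a base of positive dimension.

Otherwise either $l_1,l_2$ are independent and $a_3\notin(l_1,l_2)$, or $l_1=l_2$ and $a_3$ is irreducible modulo $l_1$. Let $Y\to X$ be the blow up with weight $2$ on $l_1$ and $1$ on the other coordinates. Its exceptional divisor $E=(e=0)$ is integral and contains a point $\frac12(1,1,1)$. In the first case $E$ has only $A_n$ points elsewhere. In the second, $Y$ is $a_3+e(l_1^2+\cdots)=0$, and it has isolated $cA$ or $cD_4$ points over a node or cusp of $a_3$. So $Y$ is terminal.

The coordinates other than $u$, together with $ul_1\in H^0(-2K_Y)$, define a morphism on $Y$. It contracts only the finitely many lines $l_1=a_3=b_4=0$. Thus $Y$ starts a Sarkisov link. Put $y_1=ul_1$ and $y_2=b_4/y_1$. This maps $Y$ birationally to
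\[
V=(y_1y_2-b_4=y_1l_2+y_2l_1+a_3=0)\subset\P(1,1,1,1,2,2).
\]
The map is an isomorphism where $l_1\ne0$. It sends $E$ onto the integral divisor $l_1=0$ of $V$, and contracts the hyperplane section $l_1=0$. So the link ends with $V$, which is not Gorenstein.
\end{proof}

By the Sarkisov program \cite{Co1}, Theorem \ref{th:A} is now reduced to the following.

\begin{thm}\label{th:main}
If $X$ has only $cA_1$ points and is not special, then every Sarkisov link starting from $X$ ends with a variety isomorphic to $X$.
\end{thm}

Fix such a link. It starts with an extraction $f\colon Y\to X$, with exceptional divisor $E$, valuation $v$ and discrepancy $a$. Put $B=-K_Y=H-aE$. In intersection numbers, curves and surfaces on $X$ stand for their strict transforms. The normalization of the strict transform of a surface $D$ is $\hat D$.

The class $B$ is in the interior of the movable cone, and $Y$ is isomorphic in codimension one to a terminal $Y'$ on which $B$ is nef and big; see \cite{Co1} and \cite[\S2]{AK}. A multiple of $B$ is free on $Y'$. Hence the corresponding $\Q$-linear system on $X$ has order $a$ along $E$, and order less than the discrepancy along any other exceptional divisor. After a small perturbation I obtain a mobile $\Q$-linear system whose general member $M\equiv H$ satisfies
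\begin{equation}\label{eq:M}
b:=v(M)>a,\qquad v'(M)<a(v',X)
\end{equation}
for the finitely many exceptional valuations $v'\ne v$ used below. In particular $M$ has multiplicity less than $1$ along the relevant curves other than the centre.

\begin{lem}\label{le:inv}
Suppose that sections of $B,B,m_1B,m_2B$ have no common zero on $Y'$, and that $m_1m_2B^3=2$ on $Y'$. Then the link ends with $X$.
\end{lem}

\begin{proof}
The anticanonical model is a double cover of $\P(1,1,m_1,m_2)$, and it is isomorphic to $Y$ in codimension one. The covering involution acts on $\Cl(Y)_\Q=\Q^2$ as a reflection. So it exchanges the two edges of the movable cone, whose ample models are the two ends of the link.
\end{proof}

To find such sections I use Kawamata--Viehweg vanishing on $Y'$. It shows that sections of $mB$ lift from a member of $|B|$ and, if $mB$ is Cartier, from the intersection of two members. The next lemma collects the tests for exclusion.

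\begin{lem}\label{le:test}
\begin{itemize}
\item[i)] $B$ is big on every $\hat D$. If $\sum m_iC_i-B$ is equivalent on $\hat D$ to an effective divisor, with $m_i\ge0$, then $B\cdot C_i>0$ for some $i$. In particular, if $D'\neq D$ is a hyperplane section with $v(D')\le a$, then $D_Y\cap D'_Y$ contains a curve of positive $B$-degree.
\item[ii)] If $C$ is a general member of a family of curves covering a surface in $X$, and $E\cdot C>0$, then $B\cdot C>M_Y\cdot C\ge0$.
\item[iii)] Let the centre be a point, and $E\cdot C\le\kappa\deg C$ for all curves $C\subset X$. Then $a^2E^3<4\kappa$, and $a\,v(D)E^3<4\kappa$ for every hyperplane section $D$.
\item[iv)] Let the centre be a point, $L$ a line with $B\cdot L<0$, and $r$ the denominator of $E\cdot L$. Let $D\supset L$ be generically smooth along $L$, and let $\gamma$ be the coefficient of $L$ in $M_{|D}$. Then on $\hat D$
\[
\gamma L^2\le B\cdot L,\qquad L^2\ge B\cdot L-D\cdot L-1-1/r .
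\]
In particular $\gamma\ge1$ if $D\cdot L\le-1-1/r$.
\end{itemize}
\end{lem}

\begin{proof}
The class $B$ is the sum of an ample and a mobile class, so it is big on $\hat D$. Its positive part there has positive degree on some $C_i$. This curve is not in the negative part, which proves i). Part ii) follows from $b>a$. For iii), intersect $E$ with the effective cycles $M_Y^2$ and $M_Y\cdot D_Y$, which have degree $4$, and recall that $E$ is negative on its own curves. Part iv) is adjunction, first to $\hat D$ and then to $L$. The different is effective, and ramification of the index one cover contributes $1-1/r$ to it.
\end{proof}

For a smooth branch $C$ at $p$, let $k_p(C)$ be the order of vanishing of $dF_{|C}$ at $p$. For a smooth curve put $d=\sum_pk_p(C)$.

\begin{lem}[cf. \cite{Me}]\label{le:curve}
If $k=k_p(C)>0$, there are coordinates in which $C$ is $x_1=x_2=x_3=0$ and $X$ is
\[
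\tau^kx_1+q(x_1,x_2,x_3)+\cdots=0,\qquad q(0,x_2,x_3)\ne0,
\]
with $q$ quadratic and the omitted terms in $\mathfrak m I_C^2$. The extraction of $C$ is the blow up with weights $(2,1,1)$. If $C$ is smooth and rational, its exceptional divisor has cube $2-\deg C-d/2$.
\end{lem}

\begin{proof}
The condition on $q$ holds because the quadratic part of $F$ has rank at least $3$. It makes the exceptional locus an irreducible divisor in a $\P(2,1,1)$-bundle over $C$. Its cube is $d/2-\deg N'$, where $N'$ is the kernel of $dF$ on $N_{C/\P^4}$, of degree $\deg C-2+d$.
\end{proof}

Let $\Pi=(y=z=0)$ be any plane and $\Gamma=\Pi\cap X$. Let $S=(z=\lambda y)$ be a general hyperplane section through $\Gamma$, let $\tilde S$ be its minimal resolution, and let $\Gamma^*$ be the total transform of $\Gamma$.

\begin{lem}\label{le:plane}
At a singular point $p$ the surface $S$ has an equation $y\alpha+\phi(\alpha,\tau)=0$ and is of type $A_r$, where $r+1=\ord\phi(0,\tau)$. For a branch $C$ of $\Gamma$ put $j(C)=\ord_C\alpha$, and put $j=0$ at smooth points of $S$. Then
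\begin{itemize}
\item[a)] $2j(C)\le r+1$ for every smooth branch $C$;
\item[b)] the numbers $j$ along a multiple line of $\Gamma$ add up to $3$.
\end{itemize}
\end{lem}

Thus $\tilde S$ is obtained locally by blowing up $\Pi$ repeatedly along $\alpha=0$. The number $r+1$ is the sum of the $j(C)$, counted with multiplicity. On the exceptional chain $f_1,\dots,f_r$ the function $\alpha$ has order $i$ along $f_i$. A smooth branch meets $f_j$, and for it $k_p=j$.

\begin{proof}
At a smooth point of $X$, the surface $S$ can be singular only at a general point of a multiple component of $\Gamma$, and there it is of type $A$. At a singular point of $X$ its quadratic part has rank at least $2$, because the hyperplanes tangent to a quadric of rank $3$ contain no pencil. So $S$ is $\alpha\beta=\tau^{r+1}$. If $dy$ is proportional to $d\tau$, then $\Gamma$ has a node, and the rank condition gives $r=1$. Hence I may assume that $dy$ involves $d\beta$, and this gives the equation.

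Suppose that $k=r+1-j(C)<j(C)$. Then $k=k_p(C)$, and the differential of the coordinate $x_1$ of Lemma \ref{le:curve} restricts to $d\alpha$, which is not zero on $\Pi$. So the general hyperplane through $\Pi$ cuts a general line in the normal plane $x_1=0$, and $q$ is not zero on it. Then $r+1=2k$, a contradiction. For b), write $S$ as $\Gamma+yA=0$. The numbers $j$ are the orders of the zeros of the cubic $A$ on the line.
\end{proof}

\begin{lem}\label{le:initial}
Let a valuation $v'$ be given by weights on $x,y,z,t$, and assume that $u$ does not divide the initial form of $F$. Then every form $G$ is, modulo $F$, a sum of monomials of weight at least $v'(G)$.
\end{lem}

\begin{proof}
If the weight of $G$ is less than $v'(G)$, the initial form of $F$ divides that of $G$ after inverting $u$, and hence before. Subtract and repeat.
\end{proof}

The same proof works for a presentation with more variables and relations, provided that $u$ is not a zero divisor modulo the initial forms of the relations.

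\section{Exclusion}

I now prove Theorem \ref{th:main}. Each extraction is either excluded or shown to satisfy Lemma \ref{le:inv}. Step 1 treats curves and Step 2 lists the extractions of points. Step 3 treats discrepancy two, and Steps 4--6 exclude the rest. References to i)--iv) are to Lemma \ref{le:test}.

\step{Step 1: curves}
Let the centre be a curve $C$. Since $\mult_CM>1$ and $M^2$ has degree $4$, we have $\deg C\le3$.

\step{Case 1.1}
Let $C$ be a line. The net $|B|$ has only isolated base points, so $B$ is nef. Moreover $B^3=d/2$ and $B^2E=3-d/2$, so $1\le d\le3$. If $d=3$, some hyperplane section $T$ is singular along $C$. Then $B^2T\le B^2(B-E)=0$, against i). If $d\le2$, two general members of $|B|$ meet in a smooth plane cubic, on which $(4/d)B$ has degree $2$. Lift a section that does not vanish at the base points, and apply Lemma \ref{le:inv}.

\step{Case 1.2}
Let $C$ be a conic whose plane cuts $X$ in $2C$. In Lemma \ref{le:curve} take for $x_2$ the equation of the conic, so that $q$ contains $x_2^2$. The base scheme of the pencil $|B|$ is then a section $\sigma\cong\P^1$ of $E\to C$, with $B\cdot\sigma=B^3=d/2-2$. By i), $d\ge5$ and $B$ is nef. If $d=6$, a member $T$ of the pencil is singular along $C$, and $B^2T\le B^2(B-E)=0$. So $d=5$. Lift the two sections of $2B_{|\sigma}=\O(1)$ and apply Lemma \ref{le:inv}. (In \cite{Me} double conics are excluded as centres. I do not rely on this.)

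\step{Case 1.3}
Let $C$ be any other plane curve. Let $D$ be a component of $\Gamma-C$, let $p\in C\cap D$, and let $m$ be their intersection number at $p$ in $\Pi$. Put $i=j(C)$, summed over branches, and $j=j(D)$. On $S$ their local intersection number is $m-ij/(r+1)$. I claim that this is at least $m/2$.

If $i\le m$, apply Lemma \ref{le:plane} a) to $D$. If $i>m$ and $C$ is smooth at $p$, then $j=m$, and I apply it to $C$. If $i>m$ and $C$ is a cubic singular at $p$, then either $j=1$ and $m\ge2$, or $(m,i,j)=(3,4,2)$. The claim holds in both cases.

Therefore $C\cdot D\ge\deg D$ on $S$, that is $(\Gamma-C)\cdot D\le0$. So $H-C$ is not big on $S$, against i).

\step{Case 1.4}
Let $C$ be a twisted cubic, and $T=(u=0)$ the hyperplane section containing it. Since $2H-E$ is nef, $0<B^2(2H-E)=d/2-3$. If $T$ is singular along $C$, it is covered by secant or tangent lines of $C$, against ii). Otherwise $N_{C/\P^3}=\O(5)^2$ forces $d=7$. Along $C$ we then have $dF=\phi_7(\omega+\phi_2du)$, with $\omega\in H^0(N^*_{C/\P^3}(5))$ and $\phi_i$ binary forms of degree $i$.

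The quadric cone over $C$ with vertex $V\in C$ has differential $\phi_1\omega_V$, and the map $V\mapsto[\omega_V]\in\P^1$ is not constant. Choose the cone $Q$ with $\omega_V=\omega$, and a linear form $l$ restricting to $\phi_1\phi_2$. The divisor $D=(Q+lu=0)$ is singular along $C$. So $T\cap D=2C+C'$ with $\deg C'=2$, and $B\cdot T\cdot D=2B^3=-1$.

If $C'$ is a smooth conic, then $E\cdot C'\le3$. Otherwise $T\cap Q$ has multiplicity $4$ at $V$, so $T$, and hence $X$, is singular at $V$. Write $C=(\tau,\tau^2,\tau^3)$ in affine coordinates $w_1,w_2,w_3$ centred at $V$. Modulo $I_C^2$, the coordinate $x_1$ restricts to $w_3-2w_1w_2+w_1^3$. This has order $3$ on the tangent line and order $1$ on the other rulings. So every ruling has $E$-degree at most $3/2$.

In all cases each component $C_i$ of $C'$ has $B\cdot C_i\ge-\frac12\deg C_i$. Since the total is $-1$, equality holds and $T_Y\cap D_Y$ contains no curve in $E$. This contradicts i).

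\step{Step 2: points}
A smooth point is not a maximal centre, by \cite{IM} or \cite[Theorem 3.1]{Co2}. Let the centre be a singular point $P$, the origin of the chart $u=1$. By Kawakita's theorem \cite{Ka} there are analytic coordinates in which $X$ is
\[
\xi\eta+\zeta^2+\theta^N=0
\]
and $f$ is one of the following weighted blow ups.
\begin{itemize}
\item \emph{Type $(s,a)$}: weights $(s,2a-s,a,1)$, with $s,a$ coprime and $s\le a\le N/2$. Here $E^3=2/(s(2a-s))$.
\item \emph{Exceptional type}: $N=3$ and weights $(1,5,3,2)$. Here $a=4$ and $E^3=1/5$.
\end{itemize}
A branch of a curve $C$ at $P$ contributes to $E\cdot C$ the least ratio between the order of a coordinate on it and the weight of that coordinate.

Take for $x,y,z,t$ the linear parts of $\xi,\eta,\zeta,\theta$. From now on
\[
\Pi=(y=z=0),\qquad L=(x=y=z=0),
\]
and $g(x,t)$, $h(x,t)$ are the quadratic parts of $\eta_{|\Pi}$, $\zeta_{|\Pi}$. For $N\ge4$ the cubic part of $\Gamma$ at $P$ is $xg$, and the curve $\alpha=0$ of Lemma \ref{le:plane} is tangent to $L$. The curves $f_i$ will be those over $P$. When $\Gamma$ has a triple point at $P$, it consists of lines through $P$ and one more component $R$. This is smooth away from $P$ and meets each line, transversally, in at most one further point.

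Type $(1,1)$ satisfies Lemma \ref{le:inv}, by projection from $P$. If $s=1$, then iii) with $\kappa=1$ gives $a\le3$.

If $s\ge2$, all hyperplanes through $L$ have $v\ge2$, so $E\cdot C\le\frac12\deg C$ for $C\ne L$. By iii), $L\subset X$ and
\[
e:=E\cdot L>\frac{a^2}{2s(2a-s)}>\frac12 .
\]
The number $k=k_P(L)\in\{2,3\}$ is the least order of $\xi,\eta,\zeta$ on $L$. The inequality and the equation of $X$ show that $\eta$ and $\zeta$ have order at least $3$ on $L$, and leave these possibilities:
\begin{itemize}
\item $k=3$ and $3\le s\le5$;
\item type $(2,3)$;
\item type $(2,5)$, with $e=7/8$ or $1$, $\ord_L\eta\ge7$ and $\ord_L\zeta\ge5$;
\item type $(3,4)$ or $(3,5)$, with $k=2$, $e=2/3$ and $\ord_L\zeta\ge a-1$.
\end{itemize}

\step{Step 3: type $(1,2)$}
If $g=0$, then $v$ is given by the weights $(1,3,2,1)$ on $x,y,z,t$. By Lemma \ref{le:initial}, $y$ divides the equation of $M$, which is absurd. So $g\ne0$ and $S_Y\in|B|$.

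By inversion of adjunction $(X,S)$ is plt. Since $K_Y+S_Y\sim0$, the transform $S'\subset Y'$ has Du Val singularities and minimal resolution $\tilde S$. Let $\Lambda$ be the pull back to $\tilde S$ of a second member of the pencil on $Y'$. It is nef and big, and $\Lambda^2$ is the degree $B^3$ of $Y'$. Moreover
\begin{equation}\label{eq:int}
0\le\Lambda\le\Gamma^*-2E_{|\tilde S},\qquad
\Lambda\text{ has an integer coefficient at }D\text{ if }\Lambda\cdot D>0 .
\end{equation}
The inequality is the negativity lemma. The second statement holds because such a $D$ is not contracted on $S'$. Along $f_1$ the divisors $\Gamma^*$ and $E$ have orders $2$ and $1$. So $\Lambda$ is supported on the configuration $\Delta$ obtained from $\Gamma^*$ by deleting $f_1$.

Lemma \ref{le:plane} determines $\Delta$. Write $T_{p,q,r}$ for the tree whose three arms have $p-1$, $q-1$, $r-1$ vertices. If $x\nmid g$, then $S$ has an $A_3$ point at $P$, and the branch tangent to $L$ attaches to $R$ an arm of $n\le4$ vertices ending with $f_2,f_3$. If $g=xt$, the branch tangent to $t=0$ attaches to $R$ an arm of $n\le2$ vertices. In the table, $P'\ne P$ is the other point where $R$ meets the line named. A single number is $j(\text{line})$ and a pair is $(j(\text{line}),j(R))$.

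{\small
\[
\begin{array}{c|c|c|c|c|c}
g&\Gamma&\text{at }P&\text{at }P'&\Delta&\text{marked}\\ \hline
x\nmid g&\text{reduced}&&&T_{p,q,n+1},\ p,q\le3&R\\
&\text{double line}&1&(0,0),(1,1)&\text{type }D,\ T_{2,3,n+2}&\\
&\text{double line}&1&(1,2),(2,1)&T_{2,4,n+2},\ T_{2,3,n+3}&R\\ \hline
x\mid g&L\not\subset\Gamma&&&\text{chain}&\\ \hline
xt&L&(2,2),(3,2)&&T_{2,3,n+2},\ T_{2,3,n+3}&\\
&L&(2,3)&&T_{3,3,n+2}&f_3\\
&2L&3&(0,0)&T_{2,4,n+3}&f_4\\
&2L&2&(0,0)&T_{2,n+2,4}&\\
&2L&2&(1,1),(1,2)&T_{2,n+2,5},\ T_{2,n+2,6}&R\\ \hline
x^2&L&(2,3),(3,3)&&D_5,\ E_6&\\
&2L&(2,2),(3,2)&&T_{2,3,4},\ T_{2,3,5}&\\
&2L&(2,3),(2,4)&&T_{2,4,4},\ T_{2,4,5}&f_{r-2}\\
&3L&3&(0,0)&T_{2,3,6}&\\
&3L&2&(0,0),(1,1)&T_{2,3,5},\ T_{2,3,6}&\\
&3L&2&(1,2),(1,3)&T_{2,3,7},\ T_{2,3,8}&
\end{array}
\]}

Only the marked rows and the last row can support a big divisor. On the marked curve $\Lambda$ has coefficient at most $1$. Indeed $R$ is reduced in $\Gamma$, while the marked $f_i$ is $f_{r-2}$, along which $y$ has order $3$ and $E$ has order $1$.

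From now on let $\Delta$ denote the support of $\Lambda$. It is one of
\begin{equation}\label{eq:six}
T_{3,3,4},\ T_{2,4,5},\ T_{2,3,7};\qquad T_{3,3,5},\ T_{2,4,6},\ T_{2,3,8}.
\end{equation}
It consists of a fibre $\Phi$ of type $\tilde E_6$, $\tilde E_7$ or $\tilde E_8$ of an elliptic fibration, a section $O$, and in the last three cases a curve $O'$ meeting $O$. The \emph{long arm} is the one containing $O$, centre included. Let $\epsilon$ and $\epsilon'$ be the coefficients of $O$ and $O'$ in $\Lambda$, with $\epsilon'=0$ if there is no $O'$.

If $D$ has multiplicity $\mu\ge3$ in $\Phi$, then $\Delta\setminus D$ is negative definite. Let $\Lambda_D$ be the divisor on $\Delta$ that has coefficient $1$ at $D$ and is orthogonal to the other components. Beyond $D$, as seen from $O$, it equals $\Phi/\mu$. If $\Lambda$ has coefficient at most $1$ at $D$, then $\Lambda\le\Lambda_D$. In that case \eqref{eq:int} gives $\Lambda\cdot D'=0$ for every $D'\ne D$ at which $\Lambda_D$ has coefficient at most $1$.

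\begin{claim}
$\Lambda=\Lambda_D$, where $D$ is on the long arm and $\mu\ge3$, or $D$ is the other curve of multiplicity $3$ in $\tilde E_7$.
\end{claim}

\begin{proof}
Consider a marked row. Look at the curves of the long arm with coefficient at most $1$ and multiplicity at least that of the marked curve. Let $D$ be the one of largest multiplicity, or the marked curve if there is none. The coefficients of $\Lambda_D$ that exceed $1$ are less than $2$. They occur on the long arm, at curves where the coefficient of $\Lambda$ also exceeds $1$. By \eqref{eq:int}, $\Lambda$ is orthogonal to every $D'\ne D$, so $\Lambda=\Lambda_D$.

In the last row take $R=(u=0)$. Since $k_{P'}(R)\ge2$, I can write $F=u^2q_2+uq_3+q_4$ with
\[
q_3=x^3+A,\qquad q_4=lx^2t+K,\qquad A\in(y,z),\quad K\in(y,z)^2.
\]
Here $l$ is linear in $y,z$, and $l=0$ when $j(R)=3$. Put $\omega=uq_2+q_3$ and $w=\omega-ylt$. Then $uw=-lt(x^2+uy)-K$, so $v(w)\ge6$. Moreover
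\[
q_2F=\Psi:=x^2(z^2lt-wx)+\omega(\omega-A)+q_2K,\qquad \omega=w+ylt.
\]
This is a cubic in $x,t$ with coefficients in $\mathbb C[y,z,w]$. So $w/y^3$ defines the elliptic fibration of $\tilde S$, and $\Phi\le3\Lambda$. The cubic contains the point $o=(x:t:1)=(z^2l:w:-yl)$.

For every $(y,z)\ne0$ and general $w$, the point $o$ is smooth. If $yl\ne0$, then $d\Psi=q_4dq_2-q_3d\omega$ at $o$. Were this zero for all $w$, the forms $q_2,q_3,q_4$ would vanish on a plane. If $y=0\ne l$, then $\Psi_x=-wx^2\ne0$. If $l=0$, then $o$ is singular only when the coefficients $A_0,K_0$ of $t^2$ in $A,K$ both vanish at $(y,z)$. This is impossible, since the quadratic part $uA_0+K_0$ of $F$ at $P'$ has rank $3$.

At $o$ either $u$ or $t$ has a pole, so $o$ defines a section lying in $\Gamma^*$. As $f_1\cdot\Phi\ge2$, this section is $O$.

Let $G$ be a general section of $nB$, with $n$ large and divisible. On the generic cubic its only pole is $o$, of order $n\epsilon$. Let $\rho$ be a parameter at $o$ with $d\rho=dx/\Psi_t$. Then $c=(G\rho^{n\epsilon})(o)$ is a homogeneous rational function of $y,z,w$ of degree $n-4n\epsilon$. It has no pole along a linear form in $y,z$, because there $o$ is smooth and $u$ is regular at the generic points of the cubic. On $\tilde S$ the form $d\rho\wedge dw$ has no zeros or poles. So the only pole of $c$ is along the fibre containing $O'=f_5$, which is $w=0$, and it has order at most $n\epsilon'$. Hence
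\[
1-4\epsilon+3\epsilon'\ge0 .
\]
Since $\Lambda$ is nef, $\epsilon\ge2\epsilon'$. So $\epsilon\le1/4$ if there is no $O'$, and $\epsilon\le2/5$ otherwise. By \eqref{eq:int} the coefficients grow linearly along the long arm while they are less than $1$. Thus its curve $D$ of multiplicity $3$ has coefficient at most $1$. Now $\Phi/3\le\Lambda\le\Lambda_D$ gives $\Lambda=\Lambda_D$.
\end{proof}

Put $m=2/\epsilon$. For $D$ on the long arm, $m=2\mu+2$ without $O'$ and $m=\mu+2$ with it. In the other case $m=7$ or $4$. Also $\Lambda^2=\Lambda\cdot\Phi/\mu=\epsilon/\mu$, so $\mu m\Lambda^2=2$.

Let $W$ have coefficients $2,4,6,\dots$ along the long arm starting from $O$, or $1,2,3,\dots$ starting from $O'$ if this is present. On the other arms, read from the centre and in the order of \eqref{eq:six}, give it the coefficients
\begin{gather*}
(5,2),(5,2);\qquad(5),(7,4,2);\qquad(7),(9,4);\\
(3,1),(3,1);\qquad(3),(4,2,1);\qquad(4),(5,2).
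\end{gather*}
Then $W\le m\Lambda$. In the first three cases $W^2=4$ and $h^0(W)\ge4$. In the last three $W^2=2$ and $h^0(W)\ge3$. Let $w$ be a function with polar divisor $\Phi$. Polynomials in $w$ give only $3$, respectively $2$, of these sections. So some $\wp\in H^0(W)$ has a double pole along $O$.

Consider the effective divisors $\Lambda$, $\mu\Lambda+\dv w$ and $m\Lambda+\dv\wp$. The first two meet only in the connected component $U$ of $\Delta\setminus D$ containing $O$. The third is numerically trivial on $U$ and does not contain $O$, so it is disjoint from $U$. Lift $w$ and $\wp$ to sections of $\mu B$ and $mB$. Together with $y,z$ they satisfy Lemma \ref{le:inv}.

\step{Step 4: types with $s\ge2$}

\step{Case 4.1}
Let $k=3$ and $3\le s\le5$. A general hyperplane section $D\supset L$ has $v(D)=3$. Along $L$ it is singular only at $P$, with an $A_5$ point, and $L^2=-1/2$ on $D$. The curve $D_Y\cap E$ is irreducible, and $D_Y$ is generically smooth or cuspidal along it. So $\hat D\to D$ has one exceptional curve, and $L^2=-\frac12-e^2/(3E^3)$ on $\hat D$. Since $3/(2a-s)\le e\le3/s$,
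\[
L^2-B\cdot L=\tfrac16(3-se)\big((2a-s)e-3\big)\ge0 .
\]
By iv), $\mult_LM\ge1$, against \eqref{eq:M}.

\step{Case 4.2}
Consider type $(2,3)$. Here $v(z)=3$, and $v(y)$ is $3$ or $4$.

Suppose that $v(y)=3$, with initial form $\theta(c_1\xi+c_2\theta^2)$. If $c_2\ne0$, then $y=z=0$ contains no curve of $E$. Every branch of $\Gamma$ contributes at least half its multiplicity to the $E$-degree. If $R$ is present, it has a branch tangent to $L$, which contributes at least $3/4$. So no component of $\Gamma$ has positive $B$-degree, against i). If $c_2=0$, then $k=3$, $g=xt$ and $L$ is double. The divisor $\Gamma^*-3E_{|\tilde S}$ does not contain $f_2$, and the rest of $\Gamma^*$ is a chain. This also contradicts i).

So $v$ is given by the weights $(2,4,3,1)$ on $x,y,z,t$. Write $F=u^2q_2+uq_3+q_4$. If $q_4$ has weight $6$, Lemma \ref{le:initial} shows that $y$ divides the equation of $M$. So $q_4$ has weight $p\ge7$, and I choose $u$ to make $p$ maximal. As $X$ is not special, $q_3$ has weight $6$. Its initial form $q_3^0$ is a combination of $t^2y$, $txz$, $x^3$. Moreover $p\le8$, since otherwise $X$ has a singularity of rank at most $2$ at the $t$-point.

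The forms $q_3^0$ and $q_4^0$ have no common prime factor other than $t$. If $t^2y$ is absent from $q_3^0$, this is because $q_4^0$ contains $t^3y$. If it is present, any other common factor would make $q_4^0$ a multiple of $q_3^0$, against the choice of $u$.

Adjoin $\omega=uq_2+q_3=-q_4/u$ with weight $p$. The initial relations are $uq_2+q_3^0$ and $u\omega+q_4^0$. If $p=8$, then $q_4^0$ contains $x^4$ and is coprime to $q_3^0$. Lemma \ref{le:initial} applies, and again $y$ divides the equation of $M$.

If $p=7$, the lemma applies after inverting $t$. For $u,t,x,z,y,\omega$, weight minus degree is $-1,0,1,2,3,4$, while the multiplicity along $L$ is at least $0,0,1,1,2,2$. Hence $\mult_LM\ge(b-1)/2>1$, a contradiction.

\step{Case 4.3}
Consider types $(2,5)$, $(3,5)$ and $(3,4)$. If $k=2$, normalize so that $\xi=x+t^2+\cdots$. Write $\equiv$ for congruence modulo functions with $v\ge5$. The forms $y,z$ vanish on $L$ and have $v\ge3$. So they are congruent to combinations of, respectively,
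\[
tx,\ t^2x,\ x^2;\qquad tx,\ x^2;\qquad tx,\ x^2,\ \zeta'=\zeta+c\,\theta\xi .
\]
I first show that $tx$ and $t^2x$ do not occur. Assume the contrary.

For type $(2,5)$, the congruence gives a cubic with $v\ge5$. Together with $t^2y$ and $t^2z$ it generates $I_L$ at the generic point. By iv), $\mult_LM\ge1$. For type $(3,5)$ the congruences give quadrics with $v\ge5$, and so do $ty$ and $tz$ corrected by multiples of $x^2$. These generate $I_L$ generically, and iv) applies with $D\cdot L\le-4/3$.

For type $(3,4)$ choose a basis $z_3,z_4$ of $\langle y,z\rangle$ with $v(z_3-tx)\ge4$ and $v(z_4)\ge4$. By iii), $v(z_4)=4$. If $\zeta'$ occurs in $z_4$, remove it from $z_3$ and argue as for type $(3,5)$. Otherwise $z_4\equiv cx^2$ with $c\ne0$. The quadrics $tz_3+x^2$, $tz_4$, $uz_4-cx^2$ have $v\ge5$ and generically generate $(y,z,x^2)$. Let $\nu$ be the order along $L$ on a general combination of them. By iv), $\nu(M)\ge1$. So $\nu$ is not the blow up of $L$, and it has weight $2$ on $z_3$ and $1$ on $x$.

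I compare $\nu$ with the Kawamata blow up \cite{Kaw} of the point of index $3$. In the chart $\xi=\varepsilon^3$, $\zeta=\varepsilon^4\bar\zeta$, $\theta=\varepsilon\bar\theta$ we have $x=\varepsilon^2\bar x$, with $\bar x=\varepsilon-\bar\theta^2+\cdots$. To first order along $L$, the form $z_3$ is a multiple of $\bar x+\bar\theta\phi$, with $\phi\in I_L$. So the weights $(2,1,1)$ on $\varepsilon,\bar\zeta,\bar\theta$ define a valuation that is at least $\nu$. It equals $3v'$, where $v'$ has weights $(2,4,3,1)$ and discrepancy $3$. Hence $3v'(M)\ge2b+1>9$, against \eqref{eq:M}.

Thus $v(y),v(z)\ge4$. For the weights $(2,4,3,1)$ on $x,y,z,t$, the initial form of $F$ is then
\[
\xi_0(y+c_1tz+c_2x^2)+z^2,\qquad \xi_0=x+t^2\ \text{ if }k=2,\quad\xi_0=x\ \text{ if }k=3,
\]
and $y\equiv-c_2x^2$. If $k=3$, then $a=5$ and $F$ contains $t^3y$. Now $c_1\ne0$ gives $N=8$, and $c_1=0\ne c_2$ gives $N=9$. Since $N\ge10$, the quartic would be special. So $k=2$.

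If $c_2\neq0$, change $z$ by a multiple of $y$ so that $v(z)=a$. Then $y=z=0$ contains no curve of $E$, and $\Gamma=2L+R$, with $R$ a conic and $E\cdot R\ge4/(2a-s)$. Both curves have negative $B$-degree, against i).

So $c_2=0$, $g=0$ and $v(y)\ge5$. By iii) this excludes type $(3,4)$. For $a=5$, the part of $F_{|\Pi}$ of weight $7$ is divisible by $x+t^2$ and is a multiple of $x^3t$. Hence it vanishes, and $\Gamma=4L$. For type $(2,5)$ we have $h\ne0$, since otherwise $x+t^2$ would divide $x^4$. For type $(3,5)$ we have $c_1\ne0$, since otherwise $v(y)\ge6$, against iii). These two cases are finished in Step 6.

\step{Step 5: type $(1,3)$ with $g\ne0$, and the exceptional type}
For type $(1,3)$ with $g\neq0$ we have $v(S)=2$.

\step{Case 5.1}
Suppose that $h$ is not a multiple of $g$. Along $f_1$ the leading coefficient of $\zeta$ is $h-\lambda g$. It has a zero $p\in f_1$ that moves with $\lambda$. On the blow up of $p$ the coordinates have orders at least $(1,5,3,1)$, so $M_{|\tilde S}$ has multiplicity more than $3$ at $p$. Its order along $f_1$ is less than $2$, by \eqref{eq:M} for the weights $(1,3,2,1)$.

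So the mobile part $M'$ of $M_{|S}$ has multiplicity more than $1$ at $p$. Intersecting with another member of the system gives $\deg M'>3$. As $E\cdot M'\le\frac13\deg M'$,
\[
\tfrac{12}5<E\cdot S\cdot M\le(4-\deg M')+\tfrac13\deg M'<2,
\]
a contradiction.

After changing $z$, I can therefore assume that $h=0$, so that $v(z)=3$. Let $T$ denote the section $z=0$, and also its equation. It is $\xi\eta$ plus terms of weight at least $6$. A branch on $T$ that is not tangent to $x=0$ contributes its multiplicity to the $E$-degree.

\step{Case 5.2}
Suppose that $x\nmid g$. Then $y=z=0$ contains no curve of $E$, and every branch of $\Gamma$ contributes at least $2/5$. By i), $B\cdot R>0$, so $R$ has no branch tangent to $g=0$. Thus $\Gamma$ contains the conic $g=0$, which is $L_1+L_2$ or $2L_1$.

On $\tilde S$ blow up the two points $g=0$ of $f_1$, which may be infinitely near. In $\Gamma^*-3E$ the new $(-1)$-curves have coefficient $0$. The rest is a tree centred at $R$. Call \emph{load} of an arm the amount by which the square of the centre grows when the arm is contracted. By i) the loads add up to more than $2$.

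The arm containing $f_1$, now a $(-4)$-curve, has load $4/5$ if $R$ is a conic, and at most $6/7$ if $R$ is a line. A reduced $L_i$ gives $3/5$ if $S$ is singular at $P_i=L_i\cap R$, and $1/3$ otherwise. A double line gives $2/3$, $1$, $6/5$, $14/13$ for the pairs $(0,0)$, $(1,1)$, $(1,2)$, $(2,1)$ at $P_1$. So $R$ is a line, say $u=0$, and $g$ divides $dF_{|R}$. Since every binary quadric lies in $(x,g)$, I can write
\[
F=Q_1Q_2+K,\qquad K\in(y,z)^2,
\]
with quadrics $Q_1\in ux+(y,z)$ and $Q_2\in uy+g+(y,z)(x,t)$. Write $K=y^2K_\lambda$ on $z=\lambda y$. The terms of $T$ of weight $4$ show that $K_0(P)=0$. So on $z=0$, up to a unit, $Q_2$ agrees with $\eta$ modulo terms of order $4$.

For general $\sigma$ consider the quartic curves
\[
C_\lambda:\quad z=\lambda y,\quad Q_2=\sigma y^2,\quad\sigma Q_1+K_\lambda=0 .
\]
The curves $C_0$ cover $T$ and have $E\cdot C_0\ge4/5$, so $B\cdot C_0\le8/5$. Each meets $L_i$ at a point $p_i\ne P$. As $X$ has rank at least $3$ at $P_i$, we have $K_\lambda(P_i)\ne0$ for general $\lambda$. So a nearby $C_\lambda$ meets $L_i$ at a general point close to $p_i$. Hence $(M\cdot C_0)_{p_i}$ is at least the coefficient $\gamma_i$ of $L_i$ in $M_{|S}$.

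On $\hat S$ we have $L_i^2=-5/2$, or $-5/4$ for the double line, and $B\cdot L_i=-2$. By iv), $\sum\gamma_i\ge8/5$. This contradicts ii).

In the remaining cases $g=xt$ or $g=x^2$. Then $F_{|L}$ vanishes to order at least $5$ at $P$, so $L\subset X$.

\step{Case 5.3}
Suppose that $T$ is singular along $L$. Then $F$ contains $zt^3$, and the coordinates can be chosen so that $X$ is $\xi\eta+z(z\cdot\text{unit}+t^3)=0$. The line $L$ is multiple in $\Gamma$, with $j=3$ at $P$.

If $g=xt$, blow up on $\tilde S$ the point $t=0$ of $f_1$ and the point $z=-t^3$ of $f_2$. If $g=x^2$, blow up $f_1\cap f_2$, and then the point $z=-t^3$ of the new curve. In $\Gamma^*-3E$ the $(-1)$-curves have coefficient $0$. The rest is a tree centred at $f_3$. Its loads add up to at most
\[
\tfrac38+\tfrac34+\tfrac79,\qquad\tfrac{10}{19}+\tfrac45+\tfrac12,\qquad\tfrac5{12}+\tfrac56+\tfrac23,
\]
for $g=xt$, for $g=x^2$ with $L$ double, and for $L$ triple. Each sum is less than $2$, against i).

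\step{Case 5.4}
Suppose that $T$ is generically smooth along $L$. Up to a unit, and modulo $z$ and terms of weight $5$, write $\eta=y+g+\phi_3+\phi_4$, with $\phi_i$ forms of degree $i$ in $x,t$. I first show that $g$ divides $\phi_3$. Assume the contrary.

Let $g=x^2$. Every curve $C\neq L$ has $E\cdot C\le\frac34\deg C$, so $E\cdot L=1$ by iii). Thus $x$ divides $\phi_3$ and $\phi_4$, the form $\phi_3$ contains $xt^2$, and $L$ is multiple in $\Gamma$. Multiply by a unit to remove $xt^3$, replace $x^2$ by $-y$ in the other quartic terms, and add a multiple of $z$. This gives a cubic with $v\ge5$, which together with $t^2z$ generates $I_L$ generically. By iv), $\mult_LM\ge1$, a contradiction.

Let $g=xt$. If $\phi_3$ contains $x^3$, then $R$ has a branch tangent to $t=0$. Otherwise $\phi_3$ contains $t^3$, and $R$ is a conic with $E\cdot R\ge4/5$. So no component of $\Gamma$ has positive $B$-degree. By i), the order of $y$ along some exceptional curve of $\hat T$ is more than three times that of $E$. Such a curve lies in $\xi=0$. Write $T$ as $\xi\eta=\theta^{n}$, with $n\le\infty$; relative to $E$, the functions $\theta,\eta,\xi$ have orders $1,5,n-5$ on it. It follows that $n\ge8$ and that $y=\eta-\xi\theta+\cdots$ has no term $\theta^3$. Then $T$ contains none of $xt^3$, $yt^2$, $yt^3$, and it is singular along $L$, a contradiction.

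So some quadric $Q_2=uy+g+yl(x,t)$ agrees with $\eta$ on $z=0$, up to a unit and terms of order $4$. Division gives $T=Q_1Q_2+y\Psi(x,t,y)$. The moving part of the pencil $\langle Q_2,y^2\rangle$ on $T$ has $B$-degree at most $-32/5+2n$, where $n$ is the degree of the fixed part. If $g\nmid\Psi(x,t,0)$, then $n\le3$, because $Q_1$ and $\Psi$ do not both vanish on a line in $g=0$. This contradicts ii). Hence, after changing the quadrics,
\[
T=Q_1Q_2+y^2K,\qquad Q_1=ux+t^2+\cdots,\qquad K=c\,ut+K_2(x,t,y).
\]
The lines in $g=0$ now have $E$-degree $1$. The quartic curves $C=(Q_2-\sigma y^2=\sigma Q_1+K=0)$ cover $T$, and $E\cdot C=B\cdot C=1$. If $c\ne0$, they meet $L$ at a general point. If $c=0$, then $C_Y$ passes through the point $o=L_Y\cap E$, which is smooth or $cA_1$ on $Y$. By ii) it is enough to show that $M_Y\cdot C\ge1$.

If $g=xt$, the lines $L$ and $L_1=(t=0)$ are reduced in $\Gamma$. By iv) on $S$, the multiplicity of $M$ along each is at least $2/3$. By Lemma \ref{le:curve}, $L$ contributes at least $1/3$ to $M_Y\cdot C$. The curve $C$ also meets $L_1$ away from $P$. If $X$ is singular there, the coordinate $x_1$ lies in $(Q_2,z)+I_{L_1}^2$, so it has order at least $2$ on $C$. Thus $L_1$ contributes at least $2/3$.

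If $g=x^2$ and $c\ne0$, apply iv) to $T$.

Finally let $g=x^2$ and $c=0$. Here $B\cdot L=-2$, $B\cdot R=-2/5$, $\mult_RM<1$ and $B\cdot S\cdot M<-16/5$. So $L$ has coefficient $\gamma>7/5$ in $M_{|S}$. Correct $Q_2$ by a multiple of $z$ so that $v(Q_2)\ge5$, and use at $o$ the coordinates $t$, $\bar x=x/t$, $\bar z=z/t^3$, $\bar\eta=Q_2/t^5$. The order along $L$ on $S$ is given by weights $(0,1,2,n)$ on these, with $n\le4$. Indeed the initial form of $Y$ is irreducible: it is $t\bar\eta$ plus a multiple of $\bar z$, or of $\bar x\bar z$, or of $\bar z^2+\cdots$. On $C$ the orders of $\bar x,\bar z,\bar\eta$ are at least $1,\infty,3$. So $(M_Y\cdot C)_o\ge\frac34\gamma>1$.

\step{Case 5.5}
Consider the exceptional type. By iii), the line $L_1=(y=z=t=0)$ lies on $X$ and $E\cdot L_1=1$. Then $v(y),v(z)\ge3$. By iv) on $S$, the line $L_1$ is multiple in $\Gamma$. The cubic part of $\Gamma$ is $xg+t^3$, so $g=ct^2$.

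If $c=0$, a general plane through $P$ in $y=0$ cuts a curve with a cusp at $P$ and $B$-degree $0$, against ii). If $c\ne0$, then $S$ has an $A_2$ point at $P$. Blow up $L_1\cap f_1$. The new curve has coefficient $0$ in $\Gamma^*-4E$. As in Case 5.2, the rest is a tree centred at $R$, now with loads at most $6/5$ and $8/11$. This contradicts i).

\step{Step 6: types $(1,3)$, $(2,5)$, $(3,5)$ with $g=0$}
The weights $(1,3,2,1)$ now define the same valuation $v'$ in the linear and in the analytic coordinates. The initial form of $F$ is $u^2q_2+uzb_2(x,t)+b_4(x,t)$, with $b_4\ne0$. The exceptional surface $\Sigma$ is a weighted plane, with coordinates $\alpha,t,\beta$ of degrees $\frac12,1,\frac32$ such that
\[
\xi=x=\alpha^2,\qquad\zeta=z+h=\alpha\beta,\qquad\eta=-\beta^2 .
\]
Write $v'(M)=2-\delta$; by \eqref{eq:M}, $\delta>0$. Let $G_0$ be the initial form of the equation of $M$. I scale the degree of that equation to $1$, so exponents are rational. Comparing degrees and weights of monomials in Lemma \ref{le:initial} gives
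\begin{equation}\label{eq:G0}
G_0\in(y,z^2)^{(1-\delta)/2}.
\end{equation}
The curve $y=0$ on $\Sigma$ is $z^2+zb_2+b_4=0$. Write $G_0=y^nG_1$, with $G_1$ not zero on some component $K$ of it. Since $y,z$ are coprime, on the normalization of $K$ we have
\begin{equation}\label{eq:G1}
\dv G_1=(1-\delta-2n)\dv z+\mathfrak e,\qquad\mathfrak e\ge0,\quad\deg\mathfrak e\le2(\delta+n).
\end{equation}

\step{Case 6.1}
For type $(3,5)$, Case 4.3 gives $b_4=x^4$ and $b_2=x(c_1t+c_0x)$ with $c_1\neq0$. So $y=0$ is irreducible, and it has a branch on which $\xi,\eta,\zeta,z$ all have order $1$. There a monomial has order at least $v-2v'$. This difference is $0$ on $y_{|\Sigma}$, so $G_1$ has order more than $1+2\delta$. But \eqref{eq:G1} bounds that order by $1+\delta$.

\step{Case 6.2}
For types $(1,3)$ and $(2,5)$ I first dispose of two degenerate situations.

If $h=0$, the type is $(1,3)$. The curve $\Gamma$ consists of lines through $P$, and $f_1$ has coefficient $0$ in $\Gamma^*-3E$. By Lemma \ref{le:plane}, the rest of $\Gamma^*$ is a union of diagrams of type $A$ and $D$. This contradicts i).

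If $\beta$ divides $y$, let $C$ be the section by a general plane through $P$ in $y=0$. Expand its two sheets in powers of $x$. On them $(\zeta,\eta)$ has orders at least $(3,5)$ and $(2,3)$, or at least $(5/2,4)$ on both. In each case $B\cdot C<0$, against ii).

\step{Case 6.3}
Now $h\ne0$ and $\beta\nmid y$. The exponent of $\beta$ in a monomial is $v-v'$ for type $(1,3)$, and at least $v-2v'$ for type $(2,5)$. So $\beta^j$ divides $G_1$, with $j>1+\delta$. By degrees, $2(\delta+n)<1/2$.

Orders on $K$ are integers, except that $\alpha$ and $\beta$ may have half-integral order over the point $\alpha=\beta=0$. At each zero of $\beta$ on $K$, the order of $z$ exceeds that of $\beta$. Otherwise the coefficient of $\mathfrak e$ would exceed $2(\delta+n)$ if $z$ vanishes there, and $1/2$ if it does not. Note that $\deg z-\deg\beta=\deg\alpha\le1$ on $K$.

Suppose that $K$ misses the point $\alpha=\beta=0$. Then $K$ is a double cover of $\P^1_{x:t}$, and $\beta$ has a single zero, of order $3$, where $z$ has order $4$. So the binary quadric $h$ has order $3$ there, which is impossible.

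Hence $K$ passes through that point, and $\dv z=\dv\alpha\beta$ is supported over it. It follows that $h$ and $z_{|K}$ are multiples of $x^2$. So the curve $y=0$ is $(z-c'x^2)(z-xl)=0$, with $l$ linear. If $l$ is not a multiple of $x$, then $\beta\ne0$ at the point $z=l=0$. By \eqref{eq:G0}, $G_0/\beta^j$ has multiplicity at least $(1-\delta)/2$ there, while its degree is less than $(1-5\delta)/2$. This is impossible. Therefore
\[
h=cx^2,\qquad b_2=c_0x^2,\qquad b_4=x^4 .
\]

\step{Case 6.4}
The only possible monomials of $F$ outside $I_L^2$ are now $t^3z$, $ut^2y$ and $t^3y$.

Suppose that $t^3z$ occurs. Then $N=6$ and the type is $(1,3)$. As $\partial F/\partial x$ vanishes on $L$, the function $\eta$ has no term $t^4$. A general plane through $L$ in $y=0$ cuts a residual cubic on which $x,z$ have order $3$ and $\eta$ has order at least $5$. Its $B$-degree is $0$, against ii).

So $t^3z$ does not occur. As $X$ is not special, $ut^2y$ does. Let $v''$ be the valuation with weights $(2,6,4,1)$ on $x,y,z,t$, which has discrepancy $4$. With $\tau=t^2$, its exceptional surface is
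\[
(x+\tau)y+z^2+zx(c_0x+c_1\tau)+x^4=0\quad\subset\ \P(1,1,2,3)_{x,\tau,z,y}.
\]
Curves of degrees $d_1,d_2$ on it have intersection number $\frac23d_1d_2$. Redefine $\delta>0$ by $v''(M)=4-2\delta$, and let $G_0$ be the new initial form, of degree $2-\delta$. Lemma \ref{le:initial} gives \eqref{eq:G0} again.

Let $m$ denote the multiplicity at the smooth point $o=(\tau=z+cx^2=0)$. Here $y(o)\ne0$, because $\beta\nmid y$. I claim that
\begin{equation}\label{eq:last}
m(G_0)>1+\delta .
\end{equation}
For type $(1,3)$, use the local coordinates $x/t$, $t^2/x$, $(z+cx^2)/x^2$. On them $v''$ has weights $(1,0,0)$ and $v$ has weights $(0,1,1)$. So $m(G_0)\ge b-\frac12v''(M)$. For type $(2,5)$, the form $G_0$ has order at least $b-v''(M)$ along the curve $\eta=\zeta=0$, which passes through $o$. This proves \eqref{eq:last}. To contradict it I use the point $p=(x=y=z=0)$.

Suppose that $c_1=0$. Let $\nu$ be the valuation at $p$ with weights $(1,2)$ on $x,z$. By \eqref{eq:G0}, $\nu(G_0)\ge2(1-\delta)$. Intersecting with the irreducible curve $z+cx^2=0$ shows that $\nu+m\le\frac32\deg$ for every other curve, and this holds for the curve itself. Hence $m(G_0)\le1+\delta/2$.

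Suppose that $c_1\ne0$. The curve $y=0$ is irreducible, with a node at $p$. The form $y'=z(c_0x+c_1\tau)+x^3$ has order $5$ on one of its branches. Let $\nu$ have weights $(1,5)$ on $x,y'$, and let $m_p$ be the multiplicity at $p$. Then $\nu(z)=3$ and $\nu(y)=6$, so \eqref{eq:G0} gives
\[
\nu(G_0)\ge3(1-\delta),\qquad m_p(G_0)\ge1-\delta .
\]
Let $\Theta$ be the member of the pencil $\langle y,y'\rangle$ through $o$. It is smooth at $p$ and meets the ample curve $y=0$ only there, so it is irreducible. Also $m(\Theta)\le2$.

If $m(\Theta)=1$, intersecting with $\Theta$ gives $\nu+m\le2\deg$ for every other curve, and $\Theta$ gives equality. If $m(\Theta)=2$, intersecting with $\Theta$ and with $x=0$ gives $\nu+2m+3m_p\le4\deg$ for every other curve, and these two curves give equality. In both cases $m(G_0)\le1+\delta$.

This contradicts \eqref{eq:last}, and completes the proof of Theorems \ref{th:main} and \ref{th:A}.\qed

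\end{document}
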